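# Interactive Estimation of Linear Forms via Affine Detectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider recovering $M$ linear forms of a signal from a convex compact set, with the error measured in the uniform norm. Each observation comes from a sensor chosen from a given family, and the choice may depend on earlier outcomes. We show that the minimax risk is determined by a testing problem with a single observation. For every signal set, collection of forms and family of sensors, our upper and lower bounds agree within a factor $4$ in accuracy and a factor $O(\ln M)$ in sample size. The estimate runs affine change detectors against its own forecasts and selects forecasts that keep the detectors silent. As a consequence, we characterize the error of interactive locally private protocols for every workload of linear queries. We also characterize shadow tomography with unentangled measurements, for all observables and at all accuracies.

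**Keywords:** hypothesis testing, convex optimization, adaptive sensing, local differential privacy, shadow tomography.

## 1 Introduction

A statistician often sees each data point only through a measurement selected from a restricted family. The restriction may come from local differential privacy [10, 19], from a limit on communication [2], or from the inability to measure several copies of a quantum state jointly [15]. A basic task in all these settings is to estimate given linear forms of the unknown distribution or state.

When the measurement is fixed, this task is well understood. Over a convex set, the minimax risk for one form is given by the Hellinger modulus of continuity [8, 24], and a union bound handles several forms [18]. Much less is known when measurements may depend on earlier outcomes. Tight bounds exist for a single form under local privacy [25] and for special collections of forms. To our knowledge, no bound tight up to logarithms has been available for an arbitrary collection.

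### 1.1 Outline

We give such a bound. Our tool is the change detection scheme of Cao, Guigues, Juditsky, Nemirovski and Xie [3]. In that scheme, the departures from a nominal signal are split into finitely many convex "shapes." Each shape receives a detector from a convex-concave saddle point problem, and monitoring all shapes at once costs a logarithmic factor. We use these detectors for estimation, and let the statistician choose the nominal signal anew at every step.

**Illustrating problem.** Each of $n$ users holds an element of $\{1,\dots,N\}$, drawn independently from an unknown distribution $x$. Given an $M\times N$ matrix $W$ of queries, we want to recover $Wx$ in the uniform norm by an $\varepsilon$-locally private protocol, where $\varepsilon\le1$. Protocols are of three types:

- *non-interactive*, when the randomizers of all users are chosen in advance;
- *sequential*, when every user speaks once, through a randomizer that may depend on earlier messages;
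- *fully interactive*, when users may speak repeatedly and in any order.

Edmonds, Nikolov and Ullman [11] characterized the non-interactive case through the smallest factorization norm $\gamma_2$ of an entrywise approximation of $W$. We settle the two interactive cases. Put $\overline W=[W;-W]$ and

$$
S(\sigma)=\sup_{y}\ \inf_{F,c}\Big\{\sigma\gamma_2(F)+\big\|(F+c\mathbf 1^T-\overline W)y\big\|_\infty:\ F+c\mathbf 1^T\ge \overline W\Big\}. \tag{1.1}
$$

Here $y$ runs over the distributions on $\{1,\dots,N\}$, $F$ over $2M\times N$ matrices, and $c$ over $\mathbf R^{2M}$. Thus the approximation must lie above the queries, but it has to be accurate only on average, and it may depend on the distribution. Proposition 4.1 states that, at confidence level $0.9$,

- the minimax error of fully interactive protocols is at least $\frac14S\big(\frac1{3\varepsilon\sqrt n}\big)$;
- the minimax error of sequential protocols, with one bit sent per user, is at most $16\,S\big(\frac{\sqrt{\ln(40M)}}{\varepsilon\sqrt n}\big)$.

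The two bounds differ by a factor $O(\sqrt{\ln(40M)})$, whatever $W$, $N$ and $n$ are.

**Paper's scope.** Sections 2 and 3 treat an arbitrary convex compact signal set and an arbitrary family of sensors. The main result is Corollary 3.1. Section 4 specializes it to local privacy, and Section 5 to quantum measurements.

**Comments.** The earlier general results for the illustrating problem leave polynomial gaps. This holds for the reductions to statistical queries [14, 19]. It also holds for the decision-estimation coefficient [6, 13], of which our quantity (3.1) is a variant. There the upper bound exceeds the lower one by the entropy of the set of models or of answers. For query release at accuracy $\alpha$, the standard bound on this entropy is of order $\alpha^{-2}\ln M\ln N$. Our gap is $\ln M$, and some such factor is necessary.

Several ingredients are borrowed.

- Using the minimax theorem to pass a battery of tests is the idea of defensive forecasting [26, 27].
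- Okoroafor, Gupta, Kleinberg and Goh [23] combined approachability with exponential weights to estimate a distribution function from threshold queries, which is a special case of our problem.
- Closest in technique is exploration by optimization [20] in the multi-agent form of Foster, Foster, Golowich and Rakhlin [12]. There, too, weights are kept on deviations rather than on models.
- The lower bound rests on an inequality of Jayram [16], which was brought to estimation in [2] and to local privacy in [9].

The new contribution is the matching pair of bounds for arbitrary forms and sensors, together with the explicit formulas (1.1) and (5.1).

### 1.2 Terminology and notation

1. We write $|\cdot|$ for the Euclidean norm, $\mathbf 1$ for the all-ones vector, and $[A;B]$ for vertical concatenation. For matrices, $\ge$ is entrywise and $\succeq$ is the semidefinite order.
2. $\gamma_2(F)$ is the infimum of $\max_i|b_i|\cdot\max_j|v_j|$ over all factorizations $F_{ij}=b_i^Tv_j$.
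3. For distributions on a finite set, $h(P,Q)=1-\sum_\omega\sqrt{P(\omega)Q(\omega)}=\frac12|\sqrt P-\sqrt Q|^2$. This function is jointly convex and does not increase under randomized post-processing.
4. All sets of outcomes, coin values and transcripts are finite.

The proofs are collected in Appendix A.

## 2 Estimation with selectable sensors: preliminaries

The unknown signal $x$ belongs to a given convex compact set $X\subset\mathbf R^N$. We want to recover $Wx\in\mathbf R^M$. Put $\|z\|=\|Wz\|_\infty$, and let $G$ be the list of the $2M$ linear forms given by the rows of $[W;-W]$. Then $\|z\|=\max_{g\in G}g(z)$.

A *sensor* $a$ is an affine map $x\mapsto a_x$ from $X$ to the distributions on a finite set. We are given a nonempty family $\mathcal A$ of sensors. A *design* $q$ is a finitely supported distribution on $\mathcal A$. To apply it, we draw $a\sim q$, then $\omega\sim a_x$, and record the outcome $\zeta=(a,\omega)$. We write $\mathbf E^q_x$ for the expectation over $\zeta$. The $h$-distance between the laws of $\zeta$ under $x$ and $y$ is

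$$
h_q(x,y)=\sum_a q(a)\,h(a_x,a_y).
$$

A *sequential procedure* makes $n$ observations. At each step it selects a sensor using its coins and the earlier outcomes.

Our lower bound covers a wider class. Consider a procedure acting on $n$ independent sources with signals $x_1,\dots,x_n$ and producing a transcript $\tau$. We call it *rectangular* if it has two properties.

**R.1.** For some nonnegative functions $\ell_s$,
$$P_{x_1,\dots,x_n}(\tau)=\prod_{s=1}^n\ell_s(\tau,x_s).$$

**R.2.** For every $s$ and $y\in X$ there is a design $q_s$ with the following property. When source $s$ carries $x$ and all other sources carry $y$, the law of $\tau$ is a post-processing, independent of $x$, of the outcome of $q_s$ applied to $x$.

**Lemma 2.1.** *Sequential procedures are rectangular. So are the following:*

(a) *fully interactive $\varepsilon$-locally private protocols, when $\mathcal A$ consists of all $\varepsilon$-private channels;*

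(b) *protocols in which every user writes at most $b$ bits in total on a public board, when $\mathcal A$ consists of all channels with $2^b$ outputs;*

(c) *separable measurements of $n$ quantum systems, when $\mathcal A$ consists of all measurements of one system.*

In the estimation problem all sources carry the same signal $x$, and an estimate $\widehat w$ is a function of the transcript. Its *$\beta$-risk* is the smallest $\alpha$ such that
$$\mathrm{Prob}_x\{\|\widehat w-Wx\|_\infty>\alpha\}\le\beta\qquad\text{for all }x\in X.$$
We denote by $\mathrm{Risk}^{\rm seq}_\beta(n)$ and $\mathrm{Risk}^{\rm rect}_\beta(n)$ the infima of the $\beta$-risk over sequential and rectangular procedures.

## 3 Estimation via affine detectors

### 3.1 Setup

For $\delta>0$, define the *resolution* of the problem as

$$
\rho(\delta)=\sup_{y\in X}\ \inf_q\ \max_{x\in X}\big\{\|x-y\|:\ h_q(x,y)\le\delta\big\}. \tag{3.1}
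$$

It refers to a task that looks much easier than estimation. A nominal signal $y$ is announced, the design is tuned to it, and we only have to notice a departure from $y$. Interchanging the supremum and the infimum in (3.1) gives the modulus of continuity of the best fixed design.

### 3.2 Construction

#### 3.2.1 Outline

The difficulty is that the good design depends on $y$. Finding a $y$ for which $h_q(x,y)$ is small may cost far more than estimating $Wx$.

We do not look for such a point. At every step we issue a random forecast $y_t\in X$, apply the design tuned to it, and feed the outcome to $2M$ detectors. The detector of shape $g$ accumulates evidence when $g(x-y_t)$ is large. We choose the law of $y_t$ so that the total evidence cannot grow in expectation by more than a negligible factor, whatever the true signal is. Individual forecasts may then be poor, but their average must be accurate.

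#### 3.2.2 Implementation: preliminaries

Fix $\delta>0$, $r>\rho(\delta)$ and a tolerance $\eta>0$, and set $\lambda=2\delta/r$. A detector is a function of the outcome $\zeta$, or equivalently an affine function of the indicator vector of $\zeta$.

**Lemma 3.1.** *For every $y\in X$ there is a design $q=q(y)$ such that, for every $g\in G$, some function $\psi$ satisfies*

$$
\max_{x\in X}\Big[\mathbf E^q_x e^{-\psi}+\mathbf E^q_y e^{\psi}+\lambda g(x-y)\Big]\le2+2\delta. \tag{3.2}
$$

*The detector $\phi_{g,y}=\psi-\ln\mathbf E_y^qe^\psi$ then satisfies*

$$
\text{(a)}\ \ \mathbf E^q_ye^{\phi_{g,y}}=1,\qquad\quad
\text{(b)}\ \ \ln\mathbf E^q_xe^{-\phi_{g,y}}\le2\delta-\lambda g(x-y)\quad\forall x\in X. \tag{3.3}
$$

Minimizing the left side of (3.2) over $\psi$ is a convex-concave saddle point problem of the type used in [3]. Here the magnitude of the departure enters through a multiplier instead of a constraint. This makes (3.3b) valid on all of $X$, so it can be summed over steps at which $g(x-y_t)$ has either sign.

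**Lemma 3.2.** *There is a finite set $Y\subset X$ such that, for every distribution $w$ on $G$, some distribution $\mu$ on $Y$ satisfies*

$$
\max_{x\in X}\ \sum_{y\in Y}\mu(y)\sum_{g\in G}w_g\,\mathbf E_x^{q(y)}e^{\phi_{g,y}}\le e^\eta. \tag{3.4}
$$

#### 3.2.3 Implementation: construction

Set $\Phi_{g,0}=0$ for all $g\in G$. At step $t=1,\dots,n$:

1. Form the weights $w_g=e^{\Phi_{g,t-1}}/\sum_{g'}e^{\Phi_{g',t-1}}$ and find $\mu_t$ satisfying (3.4).
2. Draw the forecast $y_t\sim\mu_t$, apply the design $q(y_t)$, and observe the outcome $\zeta_t$.
3. Update $\Phi_{g,t}=\Phi_{g,t-1}+\phi_{g,y_t}(\zeta_t)$ for all $g\in G$.

The estimate is $W\widehat x$, where $\widehat x=\frac1n\sum_{t=1}^ny_t\in X$.

#### 3.2.4 Characterizing performance

The guarantee does not require the signal to stay constant.

**Proposition 3.1.** *Let the signal at step $t$ be $x_t\in X$, possibly depending on everything that happened at steps $1,\dots,t-1$. For every $\beta\in(0,1)$, with probability at least $1-\beta$,*

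$$
\Big\|\frac1n\sum_{t=1}^nx_t-\widehat x\Big\|\le r\Big(1+\frac{\ln(4M/\beta)}{n\delta}+\frac{\eta}{2\delta}\Big). \tag{3.5}
$$

### 3.3 Near-optimality

**Proposition 3.2.** *Let $0\le r<\rho\big(\frac1{9n}\big)$. There is $y\in X$ such that no rectangular procedure with $n$ sources decides between the hypotheses $x=y$ and $\|x-y\|>r$ with both error probabilities at most $0.1$.*

The two propositions give our main result.

**Corollary 3.1.** *For all $X$, $W$, $\mathcal A$, $n$ and $\beta\in(0,0.1]$,*

$$
\frac12\,\rho\Big(\frac1{9n}\Big)\ \le\ \mathrm{Risk}^{\rm rect}_\beta(n)\ \le\ \mathrm{Risk}^{\rm seq}_\beta(n)\ \le\ 2\,\rho\Big(\frac{\ln(4M/\beta)}n\Big). \tag{3.6}
$$

*The right side is at most $36\ln(4M/\beta)$ times the left side. Moreover,*
$$\mathrm{Risk}^{\rm seq}_\beta(n')\le4\,\mathrm{Risk}^{\rm rect}_{0.1}(n)\qquad\text{whenever } n'\ge9n\ln(4M/\beta).$$

The resolution can also be written as a trade-off between bias and variance. For a design $q$ and a function $f$ of its outcome, define the one-sided bias

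$$
b_{g,y}(f)=\max_{x\in X}\big[g(x-y)-(\mathbf E_x^qf-\mathbf E_y^qf)\big],
$$

and set

$$
B(\delta)=\sup_{y\in X}\ \inf_q\ \max_{g\in G}\ \inf_f\Big[b_{g,y}(f)+\sqrt{\delta\,\mathbf E^q_yf^2}+\delta\|f\|_\infty\Big]. \tag{3.7}
$$

**Proposition 3.3.** *For all $\delta>0$, we have $\frac13\rho(\delta)\le B(\delta)\le\frac52\rho(\delta)$.*

**Discussion.** Up to a factor $\ln M$ in sample size, estimating $M$ forms is no harder than checking a claimed value of the signal in the same norm. Returning to a source several times, or processing sources jointly in a rectangular way, gains no more than this factor.

The logarithm cannot be removed from (3.6). Let $X$ be the set of all distributions on $\{\pm1\}^M$, let the forms be the coordinate means, and let the sample be observed directly. Then $\rho(\delta)\le2\sqrt{2\delta}$, while the classical minimax risk is of order $\sqrt{\ln M/n}$ for $2\le M\le e^n$.

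We do not determine where a given instance lies between the two sides of (3.6). We also make no claim about running time, since the set $Y$ may be large.

## 4 Locally private release of linear queries

### 4.1 Setup and performance

Let $X$ be the set of distributions on $\{1,\dots,N\}$, and let $\varepsilon\in(0,1]$. A channel $p(\omega|j)$ is *$\varepsilon$-private* if $p(\omega|j)\le e^\varepsilon p(\omega|j')$ for all $\omega,j,j'$. Such a channel defines the sensor $x\mapsto\sum_jx_jp(\cdot|j)$, and $\mathcal A$ is the family of these sensors.

In a fully interactive protocol, each message depends on the sender's datum, the sender's coins and the public history. The whole transcript must be an $\varepsilon$-private channel of each user's datum, for all values of the other data.

**Proposition 4.1.** *With $S$ given by (1.1), for all $W$, $n$ and $\beta\in(0,0.1]$,*

$$
\frac14\,S\Big(\frac1{3\varepsilon\sqrt n}\Big)\le\mathrm{Risk}^{\rm rect}_\beta(n)\le\mathrm{Risk}^{\rm seq}_\beta(n)\le16\,S\Big(\frac{\sqrt{\ln(4M/\beta)}}{\varepsilon\sqrt n}\Big).
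$$

*The upper bound holds even if every user may send only one randomized-response bit.*

Since $S(K\sigma)\le KS(\sigma)$ for $K\ge1$, the two bounds differ by a factor of at most $192\sqrt{\ln(4M/\beta)}$. For fixed $y$, the inner problem in (1.1) is a semidefinite program.

For some tasks, full interaction is exponentially more powerful than sequential interaction [17]. Proposition 4.1 shows that releasing linear queries is not such a task.

### 4.2 Illustration: multivariate distribution functions

Let the universe be $\{1,\dots,T\}^d$ with $T=2^L$. Take one query $w_u(j)=1\{j\le u\}$ for every point $u$, the inequality being coordinatewise.

**Proposition 4.2.** *Let $0<\alpha<2^{-d}$ and $\ell=\lceil\log_2(64d/\alpha)\rceil$.*

(i) *A sequential protocol with $0.1$-risk at most $\alpha$ exists whenever*
$$n\ge1024\,(\ell+3)^{2d}\,\frac{\ln(40T^d)}{\varepsilon^2\alpha^2}.$$

(ii) *Every non-interactive protocol with $0.1$-risk at most $\alpha$, even one with public coins, has*
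$$n\ge\frac{(L/4)^d}{\varepsilon^2\alpha^2}.$$

For fixed $d$, $\alpha$ and $\varepsilon$, interaction reduces the number of users from $\Omega(\ln^dM)$ to $O(\ln M)$. Hence the non-interactive characterization does not describe interactive protocols within any fixed power of $\ln M$.

## 5 Shadow tomography with unentangled measurements

Let $X$ be the set of density matrices on $\mathbf C^D$, and let the forms be $x\mapsto\mathrm{Tr}(O_ux)$ for Hermitian matrices $O_1,\dots,O_M$. This is the shadow tomography problem [1]. The sensors are the measurements of one copy: collections $E_\omega\succeq0$ with $\sum_\omega E_\omega=I$, giving the outcome $\omega$ with probability $\mathrm{Tr}(E_\omega x)$. A measurement of $n$ copies is *separable* if each of its elements is a sum of tensor products of positive semidefinite matrices.

For single-copy measurements, general upper bounds were given in [15] and lower bounds in [4]. Matching instance-wise bounds are known for Pauli observables [5]. For general observables they are known when the accuracy is below a threshold depending on the instance [7]. For the uniform norm, we remove both restrictions.

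With $\widehat O_f=\sum_\omega f(\omega)E_\omega$, formula (3.7) becomes

$$
\begin{aligned}
B(\delta)=\sup_{y}\,\inf_{\{E_\omega\}}\,\max_{O\in\{\pm O_u\}}\,\inf_{f,c}\Big\{&\mathrm{Tr}\big(y(\widehat O_f+cI-O)\big)+\Big(\delta\sum_\omega f(\omega)^2\,\mathrm{Tr}(yE_\omega)\Big)^{1/2}\\
&+\delta\|f\|_\infty:\ \ \widehat O_f+cI\succeq O\Big\}.
\end{aligned}\tag{5.1}
$$

**Corollary 5.1.** *For all $D$, $n$, $O_1,\dots,O_M$ and $\beta\in(0,0.1]$, every estimate based on a separable measurement of $n$ copies has $\beta$-risk at least $\frac15B\big(\frac1{9n}\big)$. The minimax $\beta$-risk of adaptive single-copy measurements is at most $6B\big(\frac{\ln(4M/\beta)}n\big)$.*

Entangled measurements of several copies are not covered by this result.

## Appendix A: Proofs

### A.1 Proof of Lemma 2.1

For a sequential procedure, include the coins in the transcript. The probability of a transcript is a product of coin probabilities and of one outcome probability per source, which gives R.1.

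For R.2, let $q_s$ be the law of the sensor selected at step $s$ when the earlier sources carry $y$. Given the outcome $(a,\omega)$ of $q_s$, draw the earlier history from its conditional law given $a$. Then simulate the later steps with the signal $y$.

In cases (a) and (b), the probability of a transcript given the data is a product of one factor per user, because the users' private coins are independent. Averaging over independent data gives R.1. It remains to check R.2.

- In case (a), the channel from the datum of user $s$ to the transcript is an average of $\varepsilon$-private channels. It therefore belongs to $\mathcal A$.
- In case (b), fix all coins and the data of the other users. The transcript becomes a function of the datum of user $s$ with at most $2^b$ values. Take for $q_s$ the law of this function, and post-process as in the sequential case.

In case (c), refine the measurement so that every element is a single product $\bigotimes_sE_{\tau,s}$. Then R.1 holds with $\ell_s(\tau,x)=\mathrm{Tr}(E_{\tau,s}x)$. The matrices $E_{\tau,s}\prod_{i\ne s}\mathrm{Tr}(E_{\tau,i}y)$ are positive semidefinite and sum to $I$ over $\tau$, which gives R.2. $\square$

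### A.2 Proof of Lemma 3.1

**1°.** Fix $y$ and a design $q$, and let $R=\max\{\|x-y\|:x\in X,\ h_q(x,y)\le\delta\}$. Suppose $H:=h_q(x,y)>\delta$. By convexity, the point $x'=y+(\delta/H)(x-y)\in X$ satisfies $h_q(x',y)\le\delta$. Hence

$$
\|x-y\|\le R\,\max\{1,\ h_q(x,y)/\delta\}\qquad\forall x\in X. \tag{A.1}
$$

In particular,

$$
\rho(K\delta)\le K\rho(\delta)\qquad\text{for all }K\ge1. \tag{A.2}
$$

**2°.** Since $r>\rho(\delta)$, we can choose $q$ with $R<r$. The bracket in (3.2) is continuous, convex in $\psi$ and affine in $x$, and $X$ is compact. By the minimax theorem, the infimum over $\psi$ and the maximum over $x$ can be interchanged. Minimizing outcome by outcome gives

$$
\inf_\psi\big[\mathbf E_x^qe^{-\psi}+\mathbf E_y^qe^\psi\big]=2-2h_q(x,y).
$$

So the saddle value equals $2+\max_x[\lambda g(x-y)-2h_q(x,y)]$. By (A.1),

$$
\lambda g(x-y)-2h_q(x,y)\le\frac Rr\big(2\delta+2h_q(x,y)\big)-2h_q(x,y)\le\frac{2\delta R}r<2\delta.
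$$

The saddle value is thus strictly below $2+2\delta$, and some $\psi$ satisfies (3.2).

**3°.** Relation (3.3a) holds by construction. By the arithmetic-geometric mean inequality and (3.2),

$$
\mathbf E_x^qe^{-\phi_{g,y}}=\mathbf E_x^qe^{-\psi}\cdot\mathbf E_y^qe^\psi\le\Big(1+\delta-\tfrac\lambda2g(x-y)\Big)^2 .
$$

The expression being squared is positive by (3.2). Hence $1+s\le e^s$ yields (3.3b). $\square$

### A.3 Proof of Lemma 3.2

For $y\in X$, let
$$U_y=\big\{x\in X:\ \mathbf E_x^{q(y)}e^{\phi_{g,y}}<e^\eta\ \text{ for all }g\in G\big\}.$$
This set is relatively open, and it contains $y$ by (3.3a). By compactness, there is a finite set $Y$ such that the sets $U_y$, $y\in Y$, cover $X$.

Fix $w$. For every $x\in X$, the double sum in (3.4) is at most $e^\eta$ when $\mu$ is the point mass at some $y\in Y$ with $x\in U_y$. The sum is linear in $\mu$ and affine in $x$, and $X$ is convex and compact. By the minimax theorem, a single $\mu$ serves all $x$. $\square$

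### A.4 Proof of Proposition 3.1

Define

$$
Z_t=\frac{e^{-t\eta}}{2M}\sum_{g\in G}e^{\Phi_{g,t}},\qquad
Z'_t=\frac1{2M}\sum_{g\in G}\exp\Big\{-\Phi_{g,t}+\sum_{s\le t}\big[\lambda g(x_s-y_s)-2\delta\big]\Big\}.
$$

Both sequences start at $1$. Condition on the first $t-1$ steps and on $x_t$.

We have $Z_t/Z_{t-1}=e^{-\eta}\sum_gw_ge^{\phi_{g,y_t}(\zeta_t)}$. By (3.4) with $x=x_t$, the conditional expectation of this ratio is at most $1$.

Now condition on $y_t$ as well. By (3.3b), the conditional expectation of each term of $Z'_t$ is at most the corresponding term of $Z'_{t-1}$.

It follows that $\mathbf EZ_n\le1$ and $\mathbf EZ'_n\le1$. By Markov's inequality, with probability at least $1-\beta$ both $Z_n$ and $Z_n'$ are at most $2/\beta$. On this event, for every $g\in G$,

$$
\Phi_{g,n}\le n\eta+\ln\frac{4M}\beta,\qquad
\lambda\sum_{t=1}^ng(x_t-y_t)\le\Phi_{g,n}+2n\delta+\ln\frac{4M}\beta .
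$$

Combining the two inequalities, dividing by $n\lambda=2n\delta/r$ and maximizing over $g$ gives (3.5). $\square$

### A.5 Proofs of Proposition 3.2 and Corollary 3.1

**1°.** We first reproduce Jayram's argument [16]. Fix a rectangular procedure and $x,y\in X$. For $A\subset\{1,\dots,n\}$, let $P_A$ be the law of the transcript when the sources in $A$ carry $x$ and the others carry $y$. Put $d(A)=h(P_A,P_\emptyset)$.

For disjoint $A$ and $A'$, property R.1 gives $P_AP_{A'}=P_{A\cup A'}P_\emptyset$ pointwise. Hence $h(P_A,P_{A'})=d(A\cup A')$.

Let $A_1,\dots,A_m$ be pairwise disjoint, with $m$ even. Apply the inequality $\sum_{i<j}|v_i-v_j|^2\le m\sum_i|v_i|^2$ to the vectors $v_i=\sqrt{P_{A_i}}-\sqrt{P_\emptyset}$. This gives

$$
\sum_{i<j}d(A_i\cup A_j)\le m\sum_id(A_i).
$$

A uniformly random perfect matching contains each pair with probability $1/(m-1)$. So the sets can be merged in pairs in such a way that the sum of their $d$-values grows by a factor of at most $m/(m-1)$.

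Start from the $n$ singletons, add empty sets until their number is a power of two, and merge repeatedly. Since
$$\prod_{i\ge1}(1-2^{-i})\ge\tfrac12\cdot\tfrac34\cdot\tfrac78\cdot\Big(1-\sum_{i\ge4}2^{-i}\Big)>\tfrac27,$$
we obtain

$$
d(\{1,\dots,n\})\le\frac72\sum_{s=1}^nd(\{s\}). \tag{A.3}
$$

**2°.** Choose $y$ for which the infimum in (3.1), taken with $\delta=1/(9n)$, exceeds $r$. Given a rectangular procedure, let $q_1,\dots,q_n$ be the designs that R.2 provides for this $y$, and put $q=\frac1n\sum_sq_s$.

By the choice of $y$, there is $x$ with $\|x-y\|>r$ and $h_q(x,y)\le1/(9n)$. By R.2, $d(\{s\})\le h_{q_s}(x,y)$. So (A.3) bounds the $h$-distance between the laws of the transcript under $x$ and under $y$ by $\frac72\cdot\frac19<0.4$.

On the other hand, a test between two distributions with both error probabilities at most $0.1$ forces

$$
h\ge1-2\sqrt{0.1\cdot0.9}=0.4. \tag{A.4}
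$$

This proves Proposition 3.2.

**3°.** Suppose an estimate has $0.1$-risk $\alpha$. Accept the hypothesis $x=y$ exactly when $\|\widehat w-Wy\|_\infty\le\alpha$. Against the alternative $\|x-y\|>2\alpha$, this test has both error probabilities at most $0.1$. Hence $2\alpha\ge\rho(1/(9n))$, which gives the first inequality in (3.6).

The second inequality follows from Lemma 2.1. For the third, apply Proposition 3.1 with $x_t\equiv x$ and $\delta=\ln(4M/\beta)/n$, and let $r\downarrow\rho(\delta)$ and $\eta\downarrow0$. The remaining claims follow from (A.2) and the monotonicity of $\rho$. $\square$

### A.6 Proofs of Proposition 3.3 and Corollary 5.1

**1°.** Let $p_x,p_y$ be the laws of the outcome of a design $q$, and suppose $h_q(x,y)\le\delta$. Write

$$
p_x-p_y=2\sqrt{p_y}\,(\sqrt{p_x}-\sqrt{p_y})+(\sqrt{p_x}-\sqrt{p_y})^2 .
$$

By the Cauchy–Schwarz inequality, for every $f$,

$$
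g(x-y)\le b_{g,y}(f)+2\sqrt{2\delta\,\mathbf E_y^qf^2}+2\delta\|f\|_\infty .
$$

Hence $\rho(\delta)\le3B(\delta)$.

**2°.** Let $r>\rho(\delta)$, and take $q$ and $\psi$ from Lemma 3.1. Put
$$t=e^\psi,\qquad v=\max\{1-1/t,\,-1\},\qquad f=v/\lambda .$$
Then $|v|\le1$ and $1-1/t\le v\le t-1$. Considering the cases $t\ge\frac12$ and $t<\frac12$ separately, we also get $v^2\le2(t+1/t-2)$.

By (3.2),

$$
\mathbf E_x^qv-\mathbf E_y^qv\ \ge\ 2-\mathbf E_x^qt^{-1}-\mathbf E_y^qt\ \ge\ \lambda g(x-y)-2\delta,
$$

so $b_{g,y}(f)\le2\delta/\lambda=r$. Taking $x=y$ in (3.2) gives $\mathbf E_y^qv^2\le4\delta$, so $\sqrt{\delta\,\mathbf E_y^qf^2}\le r$. Finally, $\delta\|f\|_\infty\le r/2$. Thus $B(\delta)\le\frac52r$, and letting $r\downarrow\rho(\delta)$ proves Proposition 3.3.

**3°.** In the quantum case, a design is itself a measurement. For the form $g(x)=\mathrm{Tr}(Ox)$,

$$
b_{g,y}(f)=\lambda_{\max}(O-\widehat O_f)-\mathrm{Tr}\big(y(O-\widehat O_f)\big).
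$$

This is the minimum of $\mathrm{Tr}(y(\widehat O_f+cI-O))$ over all $c$ with $\widehat O_f+cI\succeq O$. So (3.7) coincides with (5.1). Corollary 5.1 now follows from Lemma 2.1(c), Corollary 3.1 and Proposition 3.3. $\square$

### A.7 Proof of Proposition 4.1

Put $\sigma=\sqrt\delta/\varepsilon$ and $z=x-y$, so that $\mathbf 1^Tz=0$. By Corollary 3.1, it suffices to prove
$$\tfrac12S(\sigma)\le\rho(\delta)\le8S(\sigma),$$
using only randomized response for the second inequality. Steps 1° and 2° are standard estimates; compare [10] and [21].

**1°.** *For every design $q$ there is a matrix $V$, with columns of norm at most $1$, such that*

$$
h_q(x,y)\le\varepsilon^2|Vz|^2/10\qquad\text{for all }x,y. \tag{A.5}
$$

Indeed, the design is itself an $\varepsilon$-private channel $p(\zeta|j)$. With $m_\zeta=\min_jp(\zeta|j)$, we can write
$$p(\zeta|j)=m_\zeta\Big[1+\tfrac{e^\varepsilon-1}2(1+t_{\zeta j})\Big],\qquad |t_{\zeta j}|\le1.$$
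Outcomes with $m_\zeta=0$ never occur, and for the others $p_x(\zeta),p_y(\zeta)\ge m_\zeta$. Therefore

$$
h_q(x,y)=\frac12\sum_\zeta\frac{(p_x(\zeta)-p_y(\zeta))^2}{\big(\sqrt{p_x(\zeta)}+\sqrt{p_y(\zeta)}\big)^2}\le\frac{(e^\varepsilon-1)^2}{32}\sum_\zeta m_\zeta(t_\zeta^Tz)^2 .
$$

Let $V$ have the rows $\sqrt{m_\zeta}\,t_\zeta^T$. Since $\sum_\zeta m_\zeta\le1$ and $e^\varepsilon-1\le(e-1)\varepsilon$, the claim follows.

**2°.** *For every matrix $V$ with unit columns $v_j$, some design of randomized-response sensors satisfies*

$$
h_q(x,y)\ge\varepsilon^2|Vz|^2/64\qquad\text{for all }x,y. \tag{A.6}
$$

Let $\kappa=\tanh(\varepsilon/2)\ge0.46\,\varepsilon$. For $t\in\{\pm1\}^N$, the channel $p(\pm1|j)=\frac12(1\pm\kappa t_j)$ is $\varepsilon$-private. Using $(\sqrt{p_x}+\sqrt{p_y})^2\le2(p_x+p_y)$, we find that it satisfies $h(p_x,p_y)\ge\kappa^2(t^Tz)^2/8$.

Draw $t_j=\mathrm{sign}(v_j^T\xi)$ with a standard Gaussian vector $\xi$. By Bessel's inequality,
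$$\mathbf E(t^Tz)^2\ge\big|\mathbf E[\xi\,t^Tz]\big|^2=\tfrac2\pi|Vz|^2.$$
Since $0.46^2/(4\pi)>1/64$, we obtain (A.6).

**3°.** Fix $y$, let $(F,c)$ be feasible in (1.1), and put $\Delta=F+c\mathbf 1^T-\overline W\ge0$. Factor $F_{ij}=b_i^Tv_j$ with $|b_i|\le\gamma_2(F)$ and $|v_j|=1$. Unit length is achieved by appending a coordinate in which all $b_i$ vanish.

For the design of 2°, the inequality $h_q(x,y)\le\delta$ implies $|Vz|\le8\sigma$. Since $\Delta x\ge0$, we then have

$$
(\overline Wz)_i=b_i^TVz-(\Delta x)_i+(\Delta y)_i\le8\sigma\gamma_2(F)+\|\Delta y\|_\infty .
$$

Thus $\rho(\delta)\le8S(\sigma)$.

**4°.** Fix $y$ and $r>\rho(\delta)$. Take a design for which $h_q(x,y)\le\delta$ implies $\|z\|\le r$, and let $V$ be given by 1°. Then $|Vz|\le\sigma$ implies $\|z\|\le r$. Shrinking $x$ towards $y$, we get
$$\|z\|\le r+(r/\sigma)|Vz|\qquad\text{for all }x\in X.$$
By the minimax theorem, for every $i$ there is $b_i$ with $|b_i|\le r/\sigma$ such that
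$$(\overline Wz)_i-b_i^TVz\le r\qquad\text{for all }x\in X.$$

Let $F$ have the rows $b_i^TV$, and put $c_i=\max_j(\overline W-F)_{ij}$. Then $(F,c)$ is feasible in (1.1), and $\sigma\gamma_2(F)\le r$. Maximizing the last display over $x$ gives $\big((F+c\mathbf 1^T-\overline W)y\big)_i\le r$. Hence $S(\sigma)\le2r$. $\square$

### A.8 Proof of Proposition 4.2

*(i)* Fix $y$ and put $k=2^\ell$. In each coordinate, cut $\{1,\dots,T\}$ at the marginal quantiles of orders $1/k,2/k,\dots,1$, and make every quantile a separate piece. This yields at most $2k+1\le2^{\ell+2}$ intervals. Each is a single point or has marginal mass at most $1/k$.

Rounding $u$ outwards and inwards to this partition gives indicators $w_u^-\le w_u\le w_u^+$ of products of initial unions of pieces. They satisfy $(w_u^+-w_u^-)^Ty\le d/k$. Let $F$ have the rows $w_u^+$ and $-w_u^-$, and let $c=0$. This pair is feasible in (1.1).

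An initial segment of $2^{\ell+2}$ pieces is a disjoint union of at most $\ell+3$ dyadic blocks, and every piece lies in $\ell+3$ such blocks. Taking tensor products of the resulting factorizations gives $\gamma_2(F)\le(\ell+3)^d$. Thus
$$S(\sigma)\le\sigma(\ell+3)^d+d\,2^{-\ell}.$$
For the stated $n$, Proposition 4.1 bounds the minimax risk by $\alpha/2+\alpha/4<\alpha$.

*(ii)* Let $q$ be the law of the sensor used by a uniformly chosen user. In a non-interactive protocol, $q$ does not depend on the signal. Given the public coins, the messages are independent. So for all $x,y$ the $h$-distance between the laws of the transcript is at most $nh_q(x,y)$. Take $V$ from (A.5).

For a dyadic box $R$ with all sides at least $2$, let $H_R$ be the tensor Haar function, equal to $\pm1$ on $R$ and to $0$ elsewhere. Let $\#R$ be the number of points of $R$. The vectors $H_R/\sqrt{\#R}$ are orthonormal, so

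$$
\sum_R\frac{\#R}{T^d}\,\Big|\frac{VH_R}{\#R}\Big|^2\le\frac{\mathrm{Tr}(V^TV)}{T^d}\le1,\qquad\text{while}\qquad\sum_R\frac{\#R}{T^d}=L^d .
$$

Hence some box satisfies $|VH_R/\#R|^2\le L^{-d}$.

Let $x$ and $y$ be uniform on $\{H_R=1\}$ and $\{H_R=-1\}$, so that $x-y=2H_R/\#R$. The query at the centre of $R$ shows that $\|x-y\|\ge2^{1-d}$. For $\theta\in(2^d\alpha,1]$, the signals $y$ and $y+\theta(x-y)$ are therefore more than $2\alpha$ apart, and the protocol yields a test between them with both errors at most $0.1$. By (A.4) and (A.5),
$$0.4\le n\cdot\frac{\varepsilon^2}{10}\cdot4\theta^2L^{-d}.$$
Letting $\theta\downarrow2^d\alpha$ completes the proof. $\square$
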